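\documentclass{amsart}
\usepackage{amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S^{n-1}}
\newcommand{\eps}{\epsilon}
\newcommand{\p}{\partial}
\newcommand{\E}{\mathcal E}
\newcommand{\C}{\mathcal C}
\newcommand{\one}{\mathbf 1}
\newcommand{\ol}{\overline}
\newcommand{\ul}{\underline}

\begin{document}

\title[The critical dimension for $s$ close to one]{The critical dimension of the fractional one-phase problem is seven for $s$ close to one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study minimizers of the one-phase problem for $(-\Delta)^s$ and prove that, for $s$ close to $1$, seven is the first dimension in which the free boundary can be singular. The regularity in dimensions $n\le 6$ holds also for anisotropic stable operators of order close to $2$.
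\end{abstract}
\maketitle

\section{Introduction}

A good part of the theory of second order free boundary problems now has a counterpart for integro-differential operators. The basic examples are the generators of symmetric stable processes,
\begin{equation}\label{L}
Lu(x)=PV\int_{\R^n}\big(u(x+y)-u(x)\big)K(y)\,dy,\qquad K(y)=4(1-s)\frac{a(y/|y|)}{|y|^{n+2s}} .
\end{equation}
Here $0<s<1$, and $a$ is an even H\"older continuous function on $\Sph$ with $\Lambda^{-1}\le a\le\Lambda$. None of our constants will depend on the modulus of continuity of $a$. If $a$ is constant, $-L$ is a positive multiple of the fractional Laplacian $(-\Delta)^s$.

Our subject is the singularities of the one-phase problem. Its classical version, studied by Alt and Caffarelli \cite{AC}, concerns the nonnegative minimizers of
$$J_1(u)=\int|\nabla u|^2\,dx+|\{u>0\}|.$$
By the work of Weiss \cite{W}, the size of the singular set of the free boundary is governed by the first dimension in which $J_1$ has a singular minimizing cone. De Silva and Jerison \cite{DJ} found such a cone in $\R^7$. There is none for $n=3$ \cite{CJK}, for $n=4$ \cite{JS} and, by the recent preprint \cite{O}, for $n=5,6$.

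The nonlocal functional is
\begin{equation}\label{J}
J(u)=\E(u,u)+|\{u>0\}|,
\end{equation}
where
$$\E(u,v)=\frac12\iint\big(u(x)-u(z)\big)\big(v(x)-v(z)\big)K(x-z)\,dx\,dz .$$
For the fractional Laplacian it was introduced by Caffarelli, Roquejoffre and Sire \cite{CRS}, and the extension of \cite{CS1} turns it into the thin one-phase problem. Flat free boundaries are $C^{1,\gamma}$. This is due to De Silva and Roquejoffre \cite{DR} for $s=1/2$, to De Silva, Savin and Sire \cite{DSS} for all $s$, and to Ros-Oton and Weidner \cite{RW2} for the operators \eqref{L}.

Much less is known away from flat points. We call a point of the free boundary $F(u)=\p\{u>0\}$ \emph{regular} if $\{u>0\}$ is a $C^{1,\gamma}$ domain near it, and we write $\Sigma(u)$ for the set of the remaining points. For the fractional Laplacian, let $k^*(s)$ be the first dimension in which there is a global minimizer, homogeneous of degree $s$, which is singular at the origin. Then
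\begin{equation}\label{known}
\dim_{\mathcal H}\Sigma(u)\le n-k^*(s),\qquad k^*(s)\ge3,
\end{equation}
see \cite{DS} for $s=1/2$ and \cite{EKPSS} in general. For the operators \eqref{L}, regularity in the plane is studied in \cite{RW2}.

The problem of finding $k^*(s)$ was taken up by Fern\'andez-Real and Ros-Oton \cite{FR}. They showed that axially symmetric stable cones are flat for $n\le5$, and they conjectured that all stable cones are flat for $n\le 6$. We know of no value of $s$ for which the literature gives either $k^*(s)>3$ or $k^*(s)<\infty$.

Our main result determines $k^*(s)$ for $s$ near $1$ (definitions are in Section 2).

\begin{thm}\label{mainT}
There exists $s_0<1$ such that $k^*(s)=7$ for all $s\in(s_0,1)$. Precisely, for such $s$ and for the fractional Laplacian:
\begin{enumerate}
\item if $n\le6$, minimizers of $J$ have no singular free boundary points;
\item in $\R^7$ there is a global minimizer, homogeneous of degree $s$, whose positivity set is a cone $\{|x_7|<\beta_s|x|\}$ with $0<\beta_s<1$.
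\end{enumerate}
\end{thm}

Using \eqref{known}, and the cylinders over the cone in (2), we obtain the following.

\begin{cor}
Let $s\in(s_0,1)$ and $n\ge7$. For the fractional Laplacian, every minimizer satisfies $\dim_{\mathcal H}\Sigma(u)\le n-7$, and this bound is attained.
\end{cor}

The proof of regularity uses neither the extension nor a nonlocal monotonicity formula. It covers all the operators \eqref{L}.

\begin{thm}\label{mainG}
Given $n$, $\Lambda$ and $\delta>0$, there exists $s_1<1$ with the following property. Let $L$ be as in \eqref{L} with $s>s_1$, and let $u$ minimize $J$ in an open set of $\R^n$. If $n\le6$, then $F(u)$ is a $C^{1,1/2}$ hypersurface. If $n\ge7$, then $\dim_{\mathcal H}\Sigma(u)\le n-7+\delta$.
\end{thm}

Both theorems rest on a flatness theorem whose constants, unlike those of \cite{DSS,RW2}, do not depend on $s$. The norm $N$ which expresses the free boundary condition is defined in \eqref{N}.

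\begin{thm}\label{mainF}
There exist $\bar\eps,c,C>0$ and $s_2<1$, depending only on $n$ and $\Lambda$, with the following property. Let $s>s_2$, and let $u$ be a viscosity solution in $B_1$ such that, for some $p$ with $N(p)=1$,
\begin{equation}\label{flat0}
(p\cdot x-\bar\eps)_+^s\le u\le(p\cdot x+\bar\eps)_+^s\ \text{ in }B_1,\qquad (1-s)\int_{\R^n\setminus B_1}\frac{u(y)}{|y|^{n+2s}}\,dy\le\bar\eps .
\end{equation}
Then $F(u)$ is a $C^{1,1/2}$ graph in $B_{1/2}$. Moreover, for each $z\in F(u)\cap B_{1/2}$ there is $p_z$ with $N(p_z)=1$ and
\begin{equation}\label{expansion}
(p_z\cdot y-C|y|^{3/2})_+^s\le u(z+y)\le(p_z\cdot y+C|y|^{3/2})_+^s\qquad\text{for }|y|\le c .
\end{equation}
\end{thm}

The thresholds $s_0,s_1,s_2$ come from compactness arguments and are not explicit. We do not treat the other values of $s$, nor stable cones which are not minimizing. The preprint \cite{O} enters only through Theorem \ref{classical}. With \cite{JS} in its place, our proofs give $5\le k^*(s)\le7$, and Theorem \ref{mainG} with $4,5$ instead of $6,7$.

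The key observation is that $u^{1/s}$ solves the classical one-phase problem up to an error which is small \emph{relative to the flatness}, uniformly up to the free boundary. This allows us to follow the scheme of De Silva \cite{D}. The idea of deducing regularity from the limit $s\to1$ is that of Caffarelli and Valdinoci \cite{CV} for nonlocal minimal surfaces.

A limit argument alone cannot give part (2) of Theorem \ref{mainT}, since a singularity could be smoothed out at a scale which tends to $0$ as $s\to1$. We construct barriers which work at all scales. They are obtained by gluing the smooth minimizers of \cite{DJS} to domain variations, in the sense of \cite{DR,DSS}, of an exact nonlocal cone. Related perturbation and gluing arguments appear in \cite{CEL,FTW1} for capillary surfaces and in \cite{SY} for the Alt--Phillips problem. For singular cones minimizing the fractional perimeter, see \cite{P} and the work of Novaga and Paolini described there.

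Section 2 collects definitions and the known results that we use. In Section 3 we compare $L\varphi_+^s$ with $\Delta\varphi$. Theorem \ref{mainF} is proved in Section 4 and Theorem \ref{mainG} in Section 5. Section 6 deals with the cone in $\R^7$.

\section{Preliminaries}

\subsection{Notation}
Throughout, $n\ge2$ and $s\ge 7/8$. Constants depending only on $n$ and $\Lambda$, and not on $s$, are called universal. We write $t_+^s=(\max\{t,0\})^s$. Functions $v$ on $\R^n$ are assumed integrable against $(1+|y|)^{-n-2s}$, and we set
$$T(v)=(1-s)\int_{\R^n\setminus B_1}\frac{|v(y)|}{|y|^{n+2s}}\,dy,\qquad \|v\|=\int_{B_1}|v|+T(v),\qquad v_r(x)=r^{-s}v(rx).$$
For continuous $f,g\ge0$ we write
$$f\prec g\ \text{ on }E\qquad\text{if}\qquad f<g\ \text{ on }E\cap\ol{\{f>0\}} .$$
If $E$ is compact, this relation persists under small uniform perturbations which keep $\{f>0\}$ in a small neighborhood of the original set.

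\subsection{Operators close to the Laplacian}\label{norm}
Let $A=\int_{\Sph}\theta\otimes\theta\,a(\theta)\,d\theta$. We say that $L$ is \emph{$\sigma$-close to $\Delta$} if $1-s\le\sigma$ and $|A-I|\le\sigma$. We write $L_k\to\Delta$ if $L_k$ is $\sigma_k$-close to $\Delta$ with $\sigma_k\to0$.

The condition on $A$ is only a normalization. Let $S=A^{1/2}$. Replacing $u$ by $u(Sx)$ replaces $K$ by $\det S\,K(Sy)$, which is of the form \eqref{L} with a new universal $\Lambda$. The substitution $\omega=S\theta/|S\theta|$ shows that the new matrix is
$$\int_{\Sph}S^{-1}\omega\otimes S^{-1}\omega\;|S^{-1}\omega|^{2s-2}a(\omega)\,d\omega=I+O(1-s).$$

We say that the functions $v_k$ have \emph{vanishing tails} if
$$(1-s_k)\int_{\R^n}|v_k(y)|(1+|y|)^{-n-2s_k}\,dy\to0 .$$
If in addition $L_k\to\Delta$, the points $x_k$ are bounded and the $v_k$ are bounded in $C^3(B_\rho(x_k))$, then Taylor's formula gives
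\begin{equation}\label{smooth}
L_kv_k(x_k)-\Delta v_k(x_k)\to0 .
\end{equation}

\subsection{The half-space solutions}
Let $G_p(x)=(p\cdot x)_+^s$. The function $t_+^s$ is $s$-harmonic on $(0,\infty)$. Hence, in polar coordinates,
\begin{equation}\label{affine}
L\ell_+^s=0\quad\text{in }\{\ell>0\},\qquad\text{for every affine function }\ell .
\end{equation}
This holds for any bounded even $a$, regardless of its sign. Define $N$ by
\begin{equation}\label{N}
N(p)^{2s}=\Gamma(1+s)^2\int(1-\cos p\cdot y)K(y)\,dy=c_s\int_{\Sph}|p\cdot\theta|^{2s}a(\theta)\,d\theta .
\end{equation}
Here $c_s\to1$ as $s\to1$. Therefore
\begin{equation}\label{Nlim}
N_k\to|\cdot|\quad\text{in }C^1_{loc}(\R^n\setminus\{0\})\qquad\text{if }L_k\to\Delta .
\end{equation}

We record two elementary facts. The first one follows from the concavity of $t^s$:
\begin{equation}\label{el1}
|(t+b)_+^s-t_+^s|\le|b|\,|t|^{s-1},\qquad t\ne0,\ b\in\R .
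\end{equation}
The second one is that, if $|\alpha|+|q|=1$, the set $\{\theta\in\Sph:|\alpha+q\cdot\theta|<\kappa\}$ has measure at most $C\sqrt\kappa$. Consequently, for all $(\alpha,q)\neq0$,
\begin{equation}\label{el2}
\int_{\Sph}|\alpha+q\cdot\theta|^{s-1}d\theta\le C(|\alpha|+|q|)^{s-1}.
\end{equation}

\subsection{Minimizers and viscosity solutions}
Since $J(u)$ may be infinite, minimality is expressed through differences of energies.

\begin{defn}
A function $u\ge0$ on $\R^n$, with $u\in H^s_{loc}(\Omega)$, is a \emph{minimizer} in $\Omega$ if
\begin{equation}\label{min}
2\E(u,g)+\E(g,g)+\int\big(\one_{\{u+g>0\}}-\one_{\{u>0\}}\big)\ge0
\end{equation}
for all $g\in H^s(\R^n)$ with compact support in $\Omega$. It is \emph{global} if $\Omega=\R^n$. We set $F(u)=\Omega\cap\p\{u>0\}$.
\end{defn}

\begin{defn}\label{visc}
A function $u\ge0$ on $\R^n$, continuous in $\Omega$, is a \emph{viscosity solution} in $\Omega$ if:
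\begin{enumerate}
\item $Lu=0$ in $\Omega\cap\{u>0\}$;
\item whenever $x_0\in F(u)$, $\varphi$ is smooth, $\varphi(x_0)=0$, $\nabla\varphi(x_0)\ne0$, and $\varphi_+^s\le u$ (resp.\ $\varphi_+^s\ge u$) near $x_0$, we have $N(\nabla\varphi(x_0))\le1$ (resp.\ $\ge1$).
\end{enumerate}
\end{defn}

In (1) the distributional and the viscosity sense agree. Both definitions are invariant under $u\mapsto u_r$.

Minimizers are continuous and are viscosity solutions, see \cite{CRS} for the fractional Laplacian and \cite{RW1,RW2} in general. The value $\Gamma(1+s)$ of the constant in \eqref{N} is computed in \cite{FR}. It is the value for which $G_p$, with $N(p)=1$, is a critical point of $J$ under domain variations.

Let $u$ be a minimizer and $0\le\zeta\in C_c^\infty(\Omega)$. Recall that $\E(u,\zeta)=-\int uL\zeta$. Comparing $u$ with $(u-\zeta)_+$ and with $u+\zeta$, we find
\begin{align}
|\{0<u<\zeta\}|&\le2\int uL\zeta+\E(\zeta,\zeta),\label{in}\\
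2\int uL\zeta&\le\E(\zeta,\zeta)+|\operatorname{supp}\zeta| .\label{out}
\end{align}
Applied to small multiples of $\zeta$, inequality \eqref{in} gives $Lu\ge0$ in $\Omega$.

\subsection{Interior estimates}

\begin{thm}[\cite{CS2,CS3}]\label{interior}
There are universal $C,\alpha>0$ such that:
\begin{enumerate}
\item if $Lv\ge0$ in $B_1$, then $\sup_{B_{1/2}}v\le C\|v\|$;
\item if $Lv=0$ in $B_1$, then $\|v\|_{C^\alpha(B_{1/2})}\le C\|v\|$;
\item if $Lv=0$ in $B_1$ and $v\ge0$ in $\R^n$, then $\sup_{B_{1/2}}v\le C\inf_{B_{1/2}}v$.
\end{enumerate}
\end{thm}

To have the factor $1-s$ in the tail, one applies the cited results to $v\one_{B_1}$, noting that $|L(v\one_{B_1})-Lv|\le CT(v)$ in $B_{7/8}$. For the fractional Laplacian, the Poisson kernel of the ball upgrades (2) to
\begin{equation}\label{Cj}
\|v\|_{C^j(B_{1/2})}\le C_j\|v\|,\qquad j\ge1,
\end{equation}
with $C_j$ independent of $s$.

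\subsection{The classical problem}

\begin{thm}[\cite{AC,W,JS,O}]\label{classical}
Let $u$ minimize $J_1$. Outside a closed set $\Sigma(u)$, the free boundary is smooth and $|\nabla u|=1$ on it. The set $\Sigma(u)$ is empty if $n\le6$, and has Hausdorff dimension at most $n-7$ otherwise.
\end{thm}

Now let $n=7$. The cone $U_0$ of \cite{DJ} is axially symmetric and homogeneous of degree $1$. It is positive and harmonic in $\C=\{|x_7|<\beta|x|\}$, it vanishes outside $\C$, and $|\nabla U_0|=1$ on $\p\C\setminus\{0\}$. We write $U_0=U_+$, where $U$ has the same symmetries and homogeneity, is smooth in $\R^7\setminus\{0\}$, and is negative outside $\ol\C$.

Let $\nu$ be the inner normal to $\p\C$ and $H=-U_{\nu\nu}$. The linearized problem is
$$\Delta w=0\ \text{ in }\C,\qquad w_\nu+Hw=0\ \text{ on }\p\C\setminus\{0\}.$$
Let $\bar v>0$ be the first eigenfunction on $\ol\C\cap\p B_1$ for this boundary condition, extended as a function of degree $0$. Then
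$$\Delta(|x|^{-\gamma}\bar v)=(\gamma-\gamma_-)(\gamma-\gamma_+)|x|^{-\gamma-2}\bar v,\qquad\gamma_-+\gamma_+=5 .$$

\begin{thm}[\cite{DJ,DJS,FTW1,FTW2}]\label{cone}
The function $U_0$ is a global minimizer of $J_1$. It is strictly stable, that is $\gamma_-<5/2<\gamma_+$. It is also strictly minimizing, in the following sense. There are global minimizers $\ul U\prec U_0\prec\ol U$ with smooth free boundaries, and constants $\ol a,\ul a>0$, such that as $|x|\to\infty$
$$\ol U=U+(\ol a+o(1))|x|^{-\gamma_-}\bar v\ \text{ in }\C,\qquad \ul U=U-(\ul a+o(1))|x|^{-\gamma_-}\bar v\ \text{ in }\{\ul U>0\}.$$
\end{thm}

Minimality is proved in \cite{DJ}, and strict stability is contained in \cite{FTW2}. The functions $\ul U,\ol U$ and their expansions, with one of the exponents $\gamma_\pm$, are given by \cite[Theorem 1.1]{DJS}. Strict minimality appears in \cite{DJ,FTW1} in the form of barriers. These are a strict subsolution and a strict supersolution which, outside a ball, have the form $(U\mp|x|^{-\gamma}g(x/|x|))_+$ with $g>0$ and $\gamma<\gamma_+$. They rule out the exponent $\gamma_+$. Indeed, in that case every dilation of the barrier would lie beyond $\ul U$ or $\ol U$ near infinity, and sliding would force that function to equal $U_0$.

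We use the expansions in the following form. For every $M$, if $|x|$ is large then
\begin{equation}\label{slow}
\ol U\ge U+M|x|^{-5/2},\qquad\text{and}\qquad \ul U\le U-M|x|^{-5/2}\ \text{ on }\ol{\{\ul U>0\}} .
\end{equation}
To check the first inequality outside $\C$, note that its right side is positive only within distance $CM|x|^{-5/2}$ of $\C$, and that $\ol U$ is Lipschitz.

\section{The function $u^{1/s}$ and the Laplacian}

In this section we show that $L\varphi_+^s$ is close to $\Delta\varphi$ in $\{\varphi>0\}$. The error is small compared with $D^2\varphi$, and no lower bound on $\varphi$ is required.

\begin{prop}\label{key}
Given $M\ge1$, $\rho\in(0,1]$ and $\eta>0$, there exists $\sigma>0$ such that the following holds if $L$ is $\sigma$-close to $\Delta$. Let $\varphi\in C^3(B_\rho(x))$ satisfy
\begin{equation}\label{hyp}
\varphi(x)>0,\qquad M^{-1}\le\varphi(x)+|\nabla\varphi(x)|\le M,\qquad|D^2\varphi|+|D^3\varphi|\le\eps\le M,
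\end{equation}
and let $\ell(y)=\varphi(x)+\nabla\varphi(x)\cdot y$. Then
$$\Big|\int_{B_\rho}\big(\varphi_+^s(x+y)-\ell_+^s(y)\big)K(y)\,dy-\Delta\varphi(x)\Big|\le\eta\eps .$$
\end{prop}

\begin{proof}
Take $x=0$ and set $d=\varphi(0)$, $p=\nabla\varphi(0)$, $Q(\theta)=\frac12D^2\varphi(0)\theta\cdot\theta$. Fix a small $\kappa>0$. In this proof the constants may depend on $M$. The symbol $o(1)$ refers to $\sigma\to0$ with $\kappa,M,\rho$ fixed, and is uniform in $\varphi$.

For $0<r<\rho$ write
$$\tau=d+r|p|,\qquad\ell(r\theta)=\tau\,l(\theta),\qquad\varphi(r\theta)-\ell(r\theta)=\tau\,b(\theta)=r^2Q(\theta)+O(\eps r^3).$$
By \eqref{hyp}, $\tau$ is comparable to $\max\{d,r\}$. Hence $|l|\le1$, $|b|\le Cr$, and
$$\tau^{s-1}=(1+o(1))\max\{d,r\}^{s-1}.$$
In polar coordinates our integral is $4\int_0^\rho I(r)\,d\mu(r)$, where
$$d\mu=(1-s)r^{1-2s}\tau^{s-1}dr,\qquad I(r)=\int_{\Sph}\big(Q+O(\eps r)\big)\,\frac{(l+b)_+^s-l_+^s}{b}\,a\,d\theta .$$
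By \eqref{el1} the quotient lies between $0$ and $|l|^{-1/8}$, so $|I|\le C\eps$. The measure $\mu$ has bounded mass, and $d\mu\le C(1-s)\,dr/r$. Thus an interval whose endpoints have a fixed ratio has mass $o(1)$.

In particular we may restrict the integral to $r<r_1:=\min\{\rho,c\kappa\}$, where $|b|\le\kappa/2$. There the quotient equals $\one_{\{l>0\}}+o(1)$ on $\{|l|\ge\kappa\}$. The set $\{|l|<\kappa\}$ contributes at most $C\eps\kappa^{3/8}$ to $I$. So
$$I(r)=\int_{\{l>0\}}Qa\,d\theta+\eps\big(O(\kappa^{3/8})+o(1)\big).$$

We split $(0,r_1)$ into three ranges. If $r<d/M$, then $l>0$ on the whole sphere, and $\int_{\Sph} Qa=\frac12\Delta\varphi(0)+o(\eps)$. This range has mass $\frac12d^{1-s}+o(1)$. The range $d/M\le r\le d/\kappa$ has mass $o(1)$.

If $r>d/\kappa$, then $d<\kappa$ and $|p|\ge1/(2M)$. So $\{l>0\}$ differs from a hemisphere by a set of measure $O(\kappa)$. As $Qa$ is even,
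$$\int_{\{l>0\}}Qa=\tfrac14\Delta\varphi(0)+\eps\big(O(\kappa)+o(1)\big).$$
This range has mass $1-d^{1-s}+o(1)$. That remains true if the range is empty, since then $\kappa r_1\le d\le M$.

Adding the contributions, the terms with $d^{1-s}$ cancel:
$$4\int_0^\rho I\,d\mu=\big(d^{1-s}+1-d^{1-s}\big)\Delta\varphi(0)+\eps\big(O(\kappa^{3/8})+o(1)\big).$$
We conclude by choosing $\kappa$ and then $\sigma$ small.
\end{proof}

Here are two consequences of Proposition \ref{key} and \eqref{affine}. First, let $\varphi$ have at most linear growth and be smooth near a compact set $E$, with $\nabla\varphi\ne0$ on $E\cap\{\varphi=0\}$. Then
\begin{equation}\label{fixed}
L\varphi_+^s\to\Delta\varphi\quad\text{uniformly on }E\cap\{\varphi>0\},\qquad\text{as }L\to\Delta .
\end{equation}
The second consequence concerns functions which touch a solution.

\begin{cor}\label{touch}
Let $L_k\to\Delta$. Let $\varphi_k,x_k,\ell_k,\eps_k$ be as in Proposition \ref{key}, with $M,\rho$ fixed. Assume that $L_ku_k=0$ near $x_k$, that $u_k\ge(\varphi_k)_+^{s_k}$ in $B_\rho(x_k)$ with equality at $x_k$, and that
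\begin{equation}\label{tail}
\int_{\R^n\setminus B_\rho}\big|u_k(x_k+y)-(\ell_k)_+^{s_k}(y)\big|K_k(y)\,dy=o(\eps_k).
\end{equation}
Then $\Delta\varphi_k(x_k)\le o(\eps_k)$. If instead $u_k\le(\varphi_k)_+^{s_k}$, then $\Delta\varphi_k(x_k)\ge-o(\eps_k)$.
\end{cor}

\begin{proof}
Test the equation at $x_k$ with the function equal to $(\varphi_k)_+^{s_k}$ in $B_\rho(x_k)$ and to $u_k$ outside. Then subtract \eqref{affine} and apply Proposition \ref{key}.
\end{proof}

We also get the optimal growth with a universal constant.

\begin{lem}\label{growth}
Let $L$ be sufficiently close to $\Delta$, and let $u$ be a viscosity solution in $\Omega$. If $d=\operatorname{dist}(x,\{u=0\})$ and $\ol B_d(x)\subset\Omega$, then $u(x)\le Cd^s$ with $C$ universal.
\end{lem}

\begin{proof}
Assume $x=0$, $d=1$. The function $\varphi=e^{-4n|x|^2}-e^{-4n}$ has $\Delta\varphi>0$ for $|x|\ge1/2$. By \eqref{fixed}, $L\varphi_+^s>0$ in $B_1\setminus B_{1/2}$. By Harnack inequality $u\ge cu(0)$ in $B_{1/2}$, so the maximum principle gives $u\ge cu(0)\varphi_+^s$. At a point of $F(u)\cap\p B_1$ we obtain $(cu(0))^{1/s}N(\nabla\varphi)\le1$.
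\end{proof}

\section{Improvement of flatness}

In this section we prove Theorem \ref{mainF}. We write $h=u^{1/s}$.

\begin{thm}[Improvement of flatness]\label{iflat}
There are universal $\rho,\bar\sigma,\sigma_0,C>0$ such that the following holds if $L$ is $\sigma_0$-close to $\Delta$ and $0<\eps\le\bar\sigma$. Let $u$ be a viscosity solution in $B_1$ with $0\in F(u)$. Assume that $N(p)=1$ and
\begin{equation}\label{flat}
(p\cdot x-\eps)_+\le h\le(p\cdot x+\eps)_+\ \text{ in }B_1,\qquad T(u-G_p)\le\bar\sigma\eps .
\end{equation}
Then $u_\rho$ satisfies \eqref{flat} with $\rho^{1/2}\eps$ and $p'$ in place of $\eps$ and $p$, for some $p'$ with $N(p')=1$ and $|p'-p|\le C\eps$.
\end{thm}

The proof is by compactness. Let $L_k\to\Delta$ and $\eps_k\to0$. Let $u_k$ be viscosity solutions in $B_1$, with $0\in F(u_k)$, which satisfy the first condition in \eqref{flat} with $\eps_k$ and $p_k$. Assume that $N_k(p_k)=1$ and $T(u_k-G_{p_k})=o(\eps_k)$. After a rotation $p_k=|p_k|e_n$, and $|p_k|\to1$. Set
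$$D_k=B_1\cap\ol{\{u_k>0\}},\qquad w_k=\frac{h_k-p_k\cdot x}{\eps_k}\quad\text{on }D_k .$$
Then $|w_k|\le1$ and $B_1\cap\{x_n>2\eps_k\}\subset D_k\subset\{x_n\ge-2\eps_k\}$.

We will use the following remark. Let $\varphi$ be increasing in $x_n$, and let $B_{2r}(x)\subset B_1$ with $\eps_k\ll r$ and $x\in D_k$. Then
\begin{equation}\label{mono}
\varphi\le h_k\ \text{ on }D_k\cap B_{2r}(x)\quad\Longrightarrow\quad\varphi_+\le h_k\ \text{ in }B_r(x).
\end{equation}
Indeed, moving from a point of $B_r(x)\setminus D_k$ in the direction $e_n$ we meet $F(u_k)$ inside $B_{2r}(x)$, and there $\varphi\le0$.

\begin{lem}\label{limit}
Along a subsequence, $\sup_{D_k\cap B_{1/2}}|w_k-w|\to0$. The function $w$ is harmonic in $B_1$ and even in $x_n$, with $|w|\le1$ and $w(0)=0$.
\end{lem}

\begin{proof}
\textbf{Step 1.} The function $v_k=(u_k-G_{p_k})/\eps_k$ solves $L_kv_k=0$ in $B_1\cap\{x_n>2\eps_k\}$. By \eqref{el1}, $|v_k|\le|p_k\cdot x|^{s_k-1}$ in $B_1$, so $\|v_k\|\le C$. By Theorem \ref{interior}, a subsequence converges locally uniformly in $B_1\cap\{x_n>0\}$. By the mean value theorem, $v_k-w_k\to0$ locally uniformly in that set.

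On $B_1\cap\{x_n\ge0\}$ consider the half-relaxed limits (see \cite{BP})
$$w^*(x)=\limsup_{k\to\infty,\ D_k\ni z\to x}w_k(z),\qquad w_*(x)=\liminf_{k\to\infty,\ D_k\ni z\to x}w_k(z).$$
We have shown that $w^*=w_*$ where $x_n>0$.

\textbf{Step 2.} Let $P$ be a quadratic polynomial with $\Delta P>0$ which touches $w_*$ from below at $x_0$. We claim that $x_0\in\{x_n=0\}$ and $P_n(x_0)\le0$.

We may assume that the contact is strict. Along a subsequence there are $c_k\to0$ and $D_k\ni x_k\to x_0$ such that $P+c_k\le w_k$ in $D_k\cap B_{2r}(x_k)$, with equality at $x_k$ and with $r$ fixed. Let
$$\varphi_k=p_k\cdot x+\eps_k(P+c_k).$$
By \eqref{mono}, $(\varphi_k)_+\le h_k$ in $B_r(x_k)$, and $\varphi_k(x_k)=h_k(x_k)$.

The tangent function of $\varphi_k$ at $x_k$ is $\ell_k(y)=p_k\cdot(x_k+y)+O(\eps_k(1+|y|))$. By \eqref{el1},
$$|u_k(x_k+y)-(\ell_k)_+^{s_k}(y)|\le\eps_k|v_k(x_k+y)|+C\eps_k(1+|y|)\,|p_k\cdot(x_k+y)|^{s_k-1}.$$
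By \eqref{el2}, the integral of the right side against $K_k$ over $\R^n\setminus B_r$ is at most $C(r)\eps_k(1-s_k+T(v_k))$. So \eqref{tail} holds.

If $u_k(x_k)>0$ for infinitely many $k$, Corollary \ref{touch} gives $\Delta P\le0$, which is false. Hence $x_k\in F(u_k)$ for large $k$, and $x_0\in\{x_n=0\}$. The free boundary condition and \eqref{Nlim} give
$$1\ge N_k\big(p_k+\eps_k\nabla P(x_k)\big)=1+\eps_k\big(P_n(x_0)+o(1)\big).$$
This proves the claim. The symmetric statement for $w^*$ is proved in the same way.

\textbf{Step 3.} Reflect $w_*$ and $w^*$ evenly across $\{x_n=0\}$. We claim that $w_*$ is superharmonic in $B_1$. Otherwise a quadratic polynomial $P$ with $\Delta P>0$ touches it strictly from below, and by Step 2 the contact point lies on $\{x_n=0\}$. Replacing $P$ by its even part, we may assume that $P_n=0$ on this plane. For small $t>0$, a vertical translate of $P+tx_n$ touches $w_*$ from below in the upper half ball. This contradicts Step 2.

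Likewise $w^*$ is subharmonic. Since the two functions agree almost everywhere, for small balls $B$ centered at $x$ we have
$$w^*(x)\le\frac1{|B|}\int_Bw^*=\frac1{|B|}\int_Bw_*\le w_*(x).$$
So $w^*=w_*=:w$ is harmonic, and the convergence is locally uniform. Finally $w(0)=0$ because $w_k(0)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{iflat}]
A function $w$ as in Lemma \ref{limit} satisfies $|w-q\cdot x|\le C_0|x|^2$ in $B_{1/2}$, with $q\perp e_n$, $|q|\le C_0$ and $C_0=C_0(n)$. Fix $\rho<1/4$ with $5C_0\rho^2\le\rho^{3/2}$ and $2\rho^{7/8}\le\rho^{1/2}$.

We first show the following. If $\bar\sigma$ is small and $L$ is $\bar\sigma$-close to $\Delta$, then there is $p'$ with $N(p')=1$, $|p'-p|\le(C_0+1)\eps$, and
\begin{equation}\label{better}
(p'\cdot x-\rho^{3/2}\eps)_+\le h\le(p'\cdot x+\rho^{3/2}\eps)_+\quad\text{in }B_\rho .
\end{equation}
If not, Lemma \ref{limit} applies to a sequence of counterexamples. By \eqref{Nlim},
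$$p_k':=\frac{p_k+\eps_kq}{N_k(p_k+\eps_kq)}=p_k+\eps_kq+o(\eps_k).$$
Thus $|h_k-p_k'\cdot x|\le5C_0\rho^2\eps_k$ on $D_k\cap B_{2\rho}$ for large $k$. With \eqref{mono} this gives \eqref{better}, a contradiction.

It remains to bound the tail. By \eqref{el1}, $|u-G_p|\le\eps|p\cdot y|^{s-1}$ in $B_1$, and $|G_p-G_{p'}|\le C\eps|y||p\cdot y|^{s-1}$ in $\R^n$. Therefore
$$T(u_\rho-G_{p'})=\rho^s(1-s)\int_{\R^n\setminus B_\rho}\frac{|u-G_{p'}|}{|y|^{n+2s}}\le\rho^s\big(\bar\sigma+C(1-s)\big)\eps\le\bar\sigma\rho^{1/2}\eps,$$
provided $\sigma_0\le\bar\sigma$ is small enough.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainF}]
Fix a small universal $\eps\le\bar\sigma$. For $z\in F(u)\cap B_{3/4}$ consider $r^{-s}u(z+rSx)$, with $S$ as in Section \ref{norm} and $r$ small and universal. We have $|p\cdot z|\le\bar\eps$, and the tail of a half-space solution is at most $C(1-s)$. So this function satisfies the hypotheses of Theorem \ref{iflat} once $\bar\eps$ and $1-s$ are small.

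Iterating that theorem, we obtain directions which converge geometrically. Their limit gives \eqref{expansion}, with $C\eps$ in place of $C$ and with $|p_z-p|\le C\eps$. As this holds at every such $z$, the free boundary is a $C^{1,1/2}$ graph in the direction $p$, with $u>0$ exactly on its upper side.
\end{proof}

\section{The regularity of minimizers}

Theorem \ref{mainG} follows from the next proposition.

\begin{prop}\label{compact}
Let $L_k\to\Delta$ and $R_k\to\infty$. Let $u_k$ be a minimizer for $L_k$ in $B_{R_k}$, with $0\in F(u_k)$. Then a subsequence converges locally uniformly to a global minimizer $u$ of $J_1$. Limits of points of $F(u_k)$ belong to $F(u)$. Each regular point of $F(u)$ has a neighborhood in which $F(u_k)$ is a $C^{1,1/2}$ graph for all large $k$.
\end{prop}

We need nondegeneracy with a universal constant. For later use we derive it from \eqref{in} alone.

\begin{lem}\label{nondeg}
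There is a universal $\delta_0>0$ such that, if $v\ge0$ satisfies \eqref{in} for all $0\le\zeta\in C_c^\infty(B_1)$ and $\|v\|\le\delta_0$, then $v=0$ a.e.\ in $B_{1/2}$.
\end{lem}

\begin{proof}
Let $m=\|v\|>0$. Since $Lv\ge0$, we have $v<C_1m$ in $B_{1/2}$. Apply \eqref{in} to $C_1m\zeta$, where $\zeta$ is supported in $B_{3/4}$ and equals $1$ in $B_{1/2}$. We have $|L\zeta|\le C$ in $B_1$ and $|L\zeta|\le C(1-s)|y|^{-n-2s}$ outside. Hence $|\{v>0\}\cap B_{1/2}|\le Cm^2$, and so $\int_{B_{1/2}}v\le Cm^3$. For $r\le1/2$ it follows that
$$\|v_r\|\le Cr^{-n-s}m^3+Cr^sm .$$
Fix $r$ small. If $m$ is small enough, then $\|v_r\|\le m$. Since \eqref{in} is scale invariant, $\|v_{r^j}\|\le m$ for all $j$. So the averages of $v$ over $B_{r^j}$ tend to $0$. If $\delta_0$ is small, the same argument applies in $B_{1/2}(x)$ for every $x\in B_{1/2}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{compact}]
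\textbf{Step 1.} By Lemma \ref{growth}, $u_k\le C|x|^{s_k}$ in $B_{R_k/2}$. For $R\le R_k/2$ apply \eqref{out} to $(u_k)_R$, with a fixed $\zeta$ supported in $B_{1/2}$. Since $L_k\zeta\ge c(1-s_k)|y|^{-n-2s_k}$ outside $B_1$, we get $T((u_k)_R)\le C$. That is,
$$(1-s_k)\int_{\R^n\setminus B_R}\frac{u_k(y)}{|y|^{n+2s_k}}\,dy\le CR^{-s_k}.$$
Hence the $u_k$ have vanishing tails.

They are also locally equicontinuous. Indeed, if $u_k(x)\ge t>0$, then by Lemma \ref{growth} $u_k$ is positive in a ball $B_{c(t)}(x)$, and there Theorem \ref{interior} applies. So a subsequence converges locally uniformly to a function $u\ge0$. For $g\in C^\infty_c(\R^n)$,
$$\int u_kL_kg\to\int u\Delta g,\qquad\E_k(g,g)\to\int|\nabla g|^2 .$$
In particular $u$ is subharmonic, and thus $u\in H^1_{loc}$.

\textbf{Step 2.} Let $g\in C_c^\infty(\R^n)$ with $g\le0$ outside $B_R$. The last integrand in \eqref{min} is then nonpositive outside $B_R$. By Fatou's lemma,
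$$|\{u>0\}\cap B_R|\le\int\big(2\nabla u\cdot\nabla g+|\nabla g|^2\big)+|\{u+g\ge0\}\cap B_R| .$$
Given $\phi\in H^1_0(B_R)$, take $g=\phi_j-t\zeta$. Here $\phi_j\in C_c^\infty(B_R)$ converge to $\phi$ in $H^1$ and a.e., $t>0$, and $\zeta\ge0$ is a cutoff equal to $1$ in $B_R$. Letting $j\to\infty$ and then $t\to0$, we find $J_1(u)\le J_1(u+\phi)$ in $B_R$. So $u$ is a global minimizer.

\textbf{Step 3.} By Lemma \ref{nondeg}, for large $k$ the function $u_k$ vanishes on any given compact subset of the interior of $\{u=0\}$. Hence limits of points of $F(u_k)$ lie on $F(u)$.

Let $x$ be a regular point of $F(u)$, with inner normal $e$. For a small $r$,
$$(e\cdot y-\bar\eps/2)_+\le r^{-1}u(x+ry)\le(e\cdot y+\bar\eps/2)_+\quad\text{in }B_2 .$$
By the above, for large $k$ the function $r^{-s_k}u_k(x+ry)$ satisfies \eqref{flat0} with $p=e/N_k(e)$. Theorem \ref{mainF} concludes the proof.
\end{proof}

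\begin{proof}[Proof of Theorem \ref{mainG}]
By Section \ref{norm} it is enough to consider operators close to $\Delta$.

Let $n\le6$. If the statement fails, then after translations and dilations we have $L_k\to\Delta$ and minimizers $u_k$ in $B_k$, with $0\in F(u_k)$, such that $F(u_k)$ is not $C^{1,1/2}$ near $0$. This contradicts Proposition \ref{compact} and Theorem \ref{classical}.

Let $n\ge7$ and $t=n-7+\delta$. We claim that there is $k\ge2$ with the following property. If $L$ is $\frac1k$-close to $\Delta$, and $u$ is a minimizer in $B_k$ with $0\in F(u)$, then $\Sigma(u)\cap\ol B_1$ is covered by finitely many balls centered on it, with radii $r_i\le\frac12$ and $\sum r_i^t\le\frac12$.

Otherwise take counterexamples $u_k$, with limit $u$. The compact set $\Sigma(u)\cap\ol B_1$ is $\mathcal H^t$-null. So it is covered by finitely many open balls with $\sum r_i^t$ as small as we wish. By Proposition \ref{compact}, these balls cover $\Sigma(u_k)\cap\ol B_1$ for large $k$. Doubling the radii and moving the centers gives a contradiction.

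The claim applies again, after rescaling, in each ball of the cover. After $j$ steps we have a cover with $\sum r_i^t\le2^{-j}$. Hence $\mathcal H^t(\Sigma(u)\cap\ol B_1)=0$. After a dilation this applies near any free boundary point of any minimizer.
\end{proof}

This proves also part (1) of Theorem \ref{mainT}.

\section{The singular cone in dimension seven}

In this section $n=7$ and $a\equiv n/|\Sph|$. Any other constant $a$ only multiplies the minimizers by a constant. Thus $L\to\Delta$ as $s\to1$, and $N(p)=\omega_s|p|$ with $\omega_s\to1$.

For every $s$ there is a cone $\C_s=\{|x_7|<\beta_s|x|\}$ with the following property (see \cite[Section 1.4]{FR} and \cite{BB}). There is a continuous function $u_s$, homogeneous of degree $s$ and with the symmetries of $\C_s$, such that
$$u_s>0\ \text{ and }\ Lu_s=0\ \text{ in }\C_s,\qquad u_s=0\ \text{ outside }\C_s.$$
Let $d=\operatorname{dist}(\cdot,\p\C_s)$. By \cite{RS} and Hopf's lemma, $u_s/d^s$ extends continuously to $\p\C_s\setminus\{0\}$ with positive values. By symmetry these values are constant. We normalize the constant to be $\omega_s^{-s}$. Then $u_s$ is a viscosity solution in $\R^7\setminus\{0\}$.

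The next theorem is part (2) of Theorem \ref{mainT}.

\begin{thm}\label{minimal}
If $s$ is close to $1$, then $u_s$ is a global minimizer of $J$.
\end{thm}

\subsection{Uniform estimates for the cone}

\begin{lem}\label{est}
As $s\to1$ we have $\beta_s\to\beta$, and $u_s\to U_0$ locally uniformly in $\R^7$ and in $C^\infty_{loc}(\C)$. For $s$ close to $1$, $cd^s\le u_s\le Cd^s$ in $\C_s$, and
\begin{equation}\label{holder}
|u_s(x)-u_s(z)|\le C\min\{|x-z|^s,\ |x-z|\,d(x)^{s-1}\},\qquad x,z\in\R^7 .
\end{equation}
Moreover, let $x\in\C_s$ with $|x|=1$ and $d=d(x)\le1/2$. Let $\nu$ be the inner normal at the closest point of $\p\C_s$. Then
\begin{equation}\label{fine}
|\nabla u_s(x)-s\omega_s^{-s}d^{s-1}\nu|\le Cd^{s-1/2},\qquad|L'u_s(x)|\le Cd^{1/2-s},
\end{equation}
for every $L'$ of the form \eqref{L}, with the same $s$ and with an even coefficient $|a'|\le1$.
\end{lem}

\begin{proof}
\textbf{Step 1.} For small $t>0$ let $\varphi^\pm=U\pm t|x|$. Their positivity sets are cones $\{|x_7|<\beta^\pm|x|\}$, with $\beta^\pm\to\beta$ as $t\to0$. We may take $U$ harmonic in a conical neighborhood of $\ol\C\setminus\{0\}$. Then, by \eqref{fixed} and homogeneity, $\pm L(\varphi^\pm)_+^s>0$ in these cones for $s$ close to $1$.

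If $\beta_s>\beta^+$, a positive multiple of $(\varphi^+)_+^s$ lies below $u_s$ and touches it at a point where both are positive. This contradicts $Lu_s=0$. Similarly $\beta_s<\beta^-$ is impossible. Hence $\beta_s\to\beta$.

\textbf{Step 2.} Lemma \ref{growth} gives $u_s\le Cd^s$, and then \eqref{Cj} gives $|\nabla u_s|\le Cd^{s-1}$. These two bounds imply \eqref{holder}. Any limit of $u_s$ as $s\to1$ is nonnegative, homogeneous of degree $1$, harmonic in $\C$ and zero outside. So it equals $mU_0$ for some $m\ge0$. The convergence is smooth in $\C$ by \eqref{Cj}.

Suppose that $m<m'<1$. Fix $x_0\in\p\C\cap\p B_1$ and let
$$\varphi=m'U+|x-x_0|^2-8U^2 .$$
Then $\Delta\varphi(x_0)=-2$ and $|\nabla\varphi(x_0)|=m'$. For small $r$ we have $\varphi>mU$ in $\ol\C\cap\ol B_r(x_0)\setminus\{x_0\}$. So the maximum $m_s$ of $u_s^{1/s}-\varphi$ over $\ol\C_s\cap\ol B_r(x_0)$ is attained at points $x_s\to x_0$, and $(\varphi+m_s)_+^s$ touches $u_s$ from above there. Corollary \ref{touch} excludes $x_s\in\C_s$, and the free boundary condition excludes $x_s\in\p\C_s$.

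If $1<m'<m$, we argue in the same way from below with $m'U-|x-x_0|^2+8U^2$. Here we use, as in \eqref{mono}, that this function increases in the direction $\nu(x_0)$. Thus $m=1$.

\textbf{Step 3.} By Steps 1 and 2, Theorem \ref{mainF} applies at a fixed small scale around each $z\in\p\C_s$ with $1/2\le|z|\le2$. So \eqref{expansion} holds, with $p_z=\nu/\omega_s$. Since $u_s(z+y)\le C|y|^s$, it holds for all $y$ after enlarging $C$. Together with the interior convergence, this gives $u_s\ge cd^s$ in $\C_s$.

Let $x=z+d\nu$, with $z$ the closest point, and $e(y)=u_s(z+y)-G_{p_z}(y)$. By \eqref{el1},
$$|e(y)|\le C|y|^{3/2}|\nu\cdot y|^{s-1},\qquad\text{hence}\qquad\int_{B_r}|e|\le Cr^{n+s+1/2}\quad\text{for all }r>0.$$
Note that $s+1/2\le2s-3/8$, and that $Le=0$ in $B_d(d\nu)$. Rescaling \eqref{Cj}, we get $|D^je|\le Cd^{s+1/2-j}$ in $B_{d/2}(d\nu)$ for $j\le2$. This gives the first bound in \eqref{fine}. By \eqref{affine}, $L'u_s(x)=L'e(d\nu)$. Splitting this integral at $|y|=d/2$ gives the second bound.
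\end{proof}

\subsection{Barriers near infinity}
Since $\gamma_-<5/2<\gamma_+$, for small $c_0>0$ the function
$$\psi=|x|^{-5/2}\bar v-c_0|x|^{-7/2}U$$
satisfies
$$\psi>0\ \text{ and }\ \Delta\psi<0\ \text{ in }\ol\C\setminus\{0\},\qquad\psi_\nu+H\psi<0\ \text{ on }\p\C\setminus\{0\}.$$
The gradient of $U$ does not vanish in $\ol\C\setminus\{0\}$. Let $V$ be a smooth vector field on $\R^7\setminus\{0\}$, homogeneous of degree $-5/2$, which equals $\psi\nabla U/|\nabla U|^2$ in $\C$. Then $V\cdot\nabla U=\psi$ in $\C$. On $\p\C$ we have $D^2U\,\nu=-H\nu$, so that
\begin{equation}\label{robin}
V\cdot\nu>0,\qquad\nu\cdot DV\,\nu=\psi_\nu+H\psi<0\qquad\text{on }\p\C\setminus\{0\}.
\end{equation}

Choose $b_s\to0$ with $\C_s=\{U+b_s|x|>0\}$, and define
$$\chi=|x|^{s-19/4}\,(U+b_s|x|)_+^{5/4}.$$
This function is homogeneous of degree $s-7/2$, and $\chi\le C|x|^{-7/2}u_s$. Fix a smooth cutoff $0\le\xi\le1$ which vanishes in $B_{1/2}$ and equals $1$ outside $B_1$. For small $\delta>0$ and small $|t|$, define $w^t$ by
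\begin{equation}\label{wt}
w^t\big(x-t\,\xi(x)V(x)\big)=u_s(x)-t\delta\,\xi(x)\chi(x).
\end{equation}
Then $w^t\ge0$, and $\{w^t>0\}$ is the image of $\C_s$. Away from the origin its boundary is smooth, and the quotient of $(w^t)^{1/s}$ by the distance to this boundary is continuous up to it. We call $\omega_s$ times the boundary value of the quotient the \emph{slope} of $w^t$. The slope of $u_s$ is $1$.

\begin{prop}\label{outer}
There are $\delta,t_0,c>0$ such that, for $s$ close to $1$ and $0<|t|\le t_0$, the following hold in $\R^7\setminus B_2$:
\begin{enumerate}
\item $t^{-1}Lw^t\le-c|x|^{-s-7/2}$ in $\{w^t>0\}$;
\item the slope of $w^t$ is less than $1$ if $t>0$, and greater than $1$ if $t<0$;
\item $u_s\prec w^t$ if $t>0$, and $w^t\prec u_s$ if $t<0$.
\end{enumerate}
Property (3) holds also for the limits as $s\to1$.
\end{prop}

\begin{proof}
A point outside $B_2$ is the image under the map in \eqref{wt} of a point $Rx$, with $|x|=1$ and $R\ge3/2$. Let $w(z)=R^{-s}w^t(Rz)$ and $\eps=tR^{-7/2}$. Then $w\circ\Psi=f$, where
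$$\Psi(z)=z-\eps\,\xi(Rz)V(z),\qquad f=u_s-\eps\delta\chi_R,\qquad\chi_R(z)=\xi(Rz)\chi(z).$$
The cutoff equals $1$ in $B_{1/4}(x)$. In all of $\R^7$ we have $0\le f\le2u_s$ and
$$|D\Psi(z)-I|\le C\min\{|t|,\ |\eps||z|^{-7/2}\}.$$
We examine $w$ at $\Psi(x)$. For (1) we must show that $\eps^{-1}Lw(\Psi(x))\le-c$ if $x\in\C_s$. We will choose first $\delta$, then a distance $d_0$, and last $t_0$ and $s$.

\textbf{Step 1: proof of (1) when $d=d(x)\le d_0$.} Changing variables,
$$Lw(\Psi(x))=PV\int\big(f(x+y)-f(x)\big)\,K\big(\Psi(x+y)-\Psi(x)\big)\det D\Psi(x+y)\,dy .$$
The principal value is not affected. Indeed, the preimage of a ball of radius $r$ about $\Psi(x)$ differs from a symmetric set by a set of measure $O(r^{n+1})$, which contributes $O(r^{2-2s})$.

Write the kernel as $K'+K''$, where $K'(y)=K(D\Psi(x)y)\det D\Psi(x)$. The kernel $K'$ is even and homogeneous, and $|K'-K|\le C|\eps|K$. Let $L'$ be its operator. For the remainder we have
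$$|K''|\le C|\eps||y|K\ \text{ in }B_{1/4},\qquad|K''|\le C|\eps|\big(1+|x+y|^{-7/2}\big)K\ \text{ outside }B_{1/4}.$$
By \eqref{holder}, $|f(x+y)-f(x)|\le C|y|^s$. Since $(1-s)\int_0^1r^{-s}dr=1$, the contribution of $K''$ is $O(|\eps|)$. By \eqref{fine},
$$|L'u_s(x)|=|(L'-L)u_s(x)|\le C|\eps|\,d^{1/2-s}.$$

In $B_{1/4}(x)$ we have $\chi_R=\phi_+^{5/4}$, where $\phi$ is smooth with uniform bounds. For small $d$, $\phi(x)$ is comparable to $d$ and $|\nabla\phi(x)|$ is comparable to $1$. Let $\ell$ be the tangent function of $\phi$ at $x$. Then $|\chi_R(x+y)-\ell_+^{5/4}(y)|\le C|y|^2$ in $B_{1/4}$, and the tails of both functions are bounded. The function $\ell_+^{5/4}$ is convex, and for $|y|\le cd$ its second difference is at least $cd^{-3/4}(\nabla\phi(x)\cdot y)^2$. Therefore
$$L'\chi_R(x)\ge L'\ell_+^{5/4}(0)-C\ge c\,d^{5/4-2s}-C .$$
Altogether,
$$\eps^{-1}Lw(\Psi(x))\le d^{1/2-s}\big(C-c\,\delta\,d^{3/4-s}\big).$$
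Since $s\ge7/8$, this is at most $-1$ if $d_0=d_0(\delta)$ is small.

\textbf{Step 2: proof of (1) when $d(x)\ge d_0$.} Let $g=(w-u_s)/\eps$, so that $\eps^{-1}Lw=Lg$ at $\Psi(x)$. By \eqref{holder},
$$|g(\Psi(z))|\le C|z|^{-5/2}d(z)^{s-1}\quad\text{in }\R^7 .$$
So these functions have vanishing tails as $s\to1$. Let $\chi_*=|x|^{-15/4}U_0^{5/4}$. By Lemma \ref{est}, $g-(\psi-\delta\chi_*)\to0$ in $C^3(B_{d_0/2}(x))$ as $s\to1$ and $t\to0$, uniformly in $x$ and $R$. By \eqref{smooth},
$$Lg(\Psi(x))=\Delta\psi(x)-\delta\Delta\chi_*(x)+o(1).$$
On $\C\cap\p B_1$ we have $\Delta\psi\le-c$. Also $\Delta\chi_*\ge-C$ there, since $\chi_*$ is the power $5/4$ of a smooth function. So the right side is at most $-c/2$, provided $\delta$ was chosen small, independently of $d_0$.

\textbf{Step 3: proof of (2) and (3).} Let $x\in\p\C_s$, with inner normal $\nu$. Since $\chi=o(d^s)$, the slope of $w$ at $\Psi(x)$ is
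$$|D\Psi(x)^{-T}\nu|=1+\eps\,\nu\cdot DV(x)\nu+O(\eps^2).$$
Now (2) follows from \eqref{robin} and $\beta_s\to\beta$.

By \eqref{robin}, the vector $V(x)$ points into $\C_s$ along $\p\C_s\cap B_c(x)$. Moreover $V(x)\cdot\nabla u_s\ge c$ in $\C_s\cap B_c(x)$, with $c$ independent of $\delta$. Near $\p\C_s$ this follows from \eqref{fine}. Elsewhere it follows from $V\cdot\nabla u_s\to\psi$.

Integrate along the segment between $x$ and $\Psi(x)$. If $\eps>0$ and $\Psi(x)\in\ol\C_s$, we get $u_s(x)\ge u_s(\Psi(x))+c\eps$. If $\eps<0$ and $x\in\ol\C_s$, we get $u_s(\Psi(x))\ge u_s(x)+c|\eps|$. This gives (3) as soon as $\delta\chi\le c/2$ on $\p B_1$. The same argument applies to the limit functions.
\end{proof}

\subsection{Global barriers}
Fix $t=t_0$. Let $\ol w$ and $\ul w$ be the limits of $w^{t}$ and $w^{-t}$ as $s\to1$. The positivity sets converge as well. Outside $B_2$ we have $\ul w\prec U_0\prec\ol w$, and by \eqref{wt}
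\begin{equation}\label{fast}
\ol w\le U+C|x|^{-5/2}\ \text{ on }\ol{\{\ol w>0\}},\qquad\ul w\ge U-C|x|^{-5/2}.
\end{equation}

The dilations $\mu\ol U(x/\mu)$ and $\mu\ul U(x/\mu)$ converge to $U_0$ as $\mu\to0$, together with their positivity sets. Replacing $\ol U,\ul U$ by such dilations, we may assume that
\begin{equation}\label{o1}
\ol U\prec\ol w,\qquad\ul w\prec\ul U\qquad\text{on }\ol B_4\setminus B_2 .
\end{equation}
By \eqref{slow} and \eqref{fast}, the order is reversed far away. So there is $R>4$ with
\begin{equation}\label{o2}
\ol w\prec\ol U,\qquad\ul U\prec\ul w\qquad\text{on }\ol B_{R+2}\setminus B_R .
\end{equation}

Write $\ol U=\ol\Phi_+$ and $\ul U=\ul\Phi_+$, where $\ol\Phi,\ul\Phi$ are smooth, and negative outside the closures of their positivity sets. In $\ol B_{R+3}$ define
$$\ol\varphi=(1-\tau)\ol\Phi-\tau^2|x|^2,\qquad\ul\varphi=(1+\tau)\ul\Phi-\tau^2\big((R+3)^2-|x|^2\big).$$
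Then $\Delta\ol\varphi=-14\tau^2$ on $\{\ol\varphi\ge0\}$, and $\Delta\ul\varphi=14\tau^2$ on $\{\ul\varphi\ge0\}$. On the respective zero sets,
$$|\nabla\ol\varphi|=1-\tau+O(\tau^2),\qquad|\nabla\ul\varphi|=1+\tau+O(\tau^2).$$

Fix $\tau>0$ small, and then take $s$ close to $1$. The slope of $\ol\varphi_+^s$ is less than $1$, and that of $\ul\varphi_+^s$ is greater than $1$. The relations \eqref{o1} and \eqref{o2} hold with $\ol\varphi_+^s,\ul\varphi_+^s,w^t,w^{-t}$ in place of $\ol U,\ul U,\ol w,\ul w$. Also $\ul\varphi_+^s\prec u_s\prec\ol\varphi_+^s$ on $\ol B_{R+2}$. Define
$$\ol W=\begin{cases}\ol\varphi_+^s&\text{in }B_3,\\ \min\{\ol\varphi_+^s,w^t\}&\text{in }B_{R+1}\setminus B_3,\\ w^t&\text{outside }B_{R+1}.\end{cases}$$
Define $\ul W$ in the same way, with $\ul\varphi$, $w^{-t}$ and the maximum. These functions are continuous, and
\begin{equation}\label{order}
\ul W\prec u_s\prec\ol W\ \text{ on }\R^7,\qquad\ol W(0)>0,\qquad\ul W=0\ \text{ near }0 .
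\end{equation}
Moreover $\ol W\le\ol\varphi_+^s$ in $B_{R+2}$ and $\ol W\le w^t$ outside $B_2$. The opposite inequalities hold for $\ul W$.

\begin{lem}\label{nocontact}
If $s$ is close to $1$, the following holds. Let $v\ge0$ satisfy $Lv=0$ near a point $x$ with $v(x)>0$. If $v\le\ol W$ in $\R^7$, then $v(x)<\ol W(x)$. If $v\ge\ul W$ in $\R^7$, then $v(x)>\ul W(x)$.
\end{lem}

\begin{proof}
Suppose that $v\le\ol W$ with equality at $x$. There are two cases. In the first one, $|x|\le R+1$ and $v(x)=\ol\varphi^s_+(x)$. Then $v\le\ol\varphi_+^s$ in $B_1(x)$, and $v(z)\le C(1+|z|)^s$ in $\R^7$. By Proposition \ref{key} and \eqref{affine},
$$0=Lv(x)\le-14\tau^2+o(1)\quad\text{as }s\to1,$$
uniformly in $v$ and $x$.

In the second case, $|x|\ge3$ and $v(x)=w^t(x)$. Since $v\le w^t+C\one_{B_2}$, Proposition \ref{outer} gives
$$0=Lv(x)\le-ct|x|^{-s-7/2}+C(1-s)|x|^{-7-2s}.$$
Both cases are impossible for $s$ close to $1$. The proof for $\ul W$ is the same, with $v\ge0$ used to bound the tail.
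\end{proof}

\subsection{Contact at the fixed boundary}
From now on $s$ is fixed, and constants may depend on it. By \eqref{holder}, $u_s\in H^s_{loc}(\R^7)$. The direct method gives a function $v\ge0$ which minimizes $J$ among the functions $u_s+g$, with $g\in H^s(\R^7)$ and $g=0$ outside $B_1$. We want to show that $v=u_s$. Two lemmas are needed to handle contact points on $\p B_1$.

\begin{lem}\label{cont}
The function $v$ is continuous in $\R^7$.
\end{lem}

\begin{proof}
Only the points of $\p B_1$ need an argument. Let $v_0$ solve $Lv_0=0$ in $B_1$, with $v_0=u_s$ outside. It is continuous in $\R^7$. The difference $v_0-v$ is the Green potential in $B_1$ of the measure $\mu=Lv\ge0$. Set $\varrho(z)=1-|z|$. By \cite{ChS}, the Green function is at most
$$C\min\big\{|x-z|^{2s-n},\ \varrho(x)^s\varrho(z)^s|x-z|^{-n}\big\}.$$
Applying \eqref{out} with a cutoff of height $r^s$, we get $\mu(B_r(z))\le Cr^{n-s}$ for $r\le\varrho(z)/2$. Summing over Whitney cubes, $\int_{B_r(x)\cap B_1}\varrho^s\,d\mu\le Cr^n$ for $r\ge\varrho(x)/2$. A dyadic decomposition about $x$ now gives
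$$0\le v_0(x)-v(x)\le C\varrho(x)^s\big(1+|\log\varrho(x)|\big).\qedhere$$
\end{proof}

The second lemma says that one half of the free boundary condition follows from \eqref{in} alone.

\begin{lem}\label{onesided}
Let $u\ge0$ be continuous and satisfy \eqref{in} in a ball about $0$, with $0\in\ol{\{u>0\}}$. If $u\le G_q+o(|x|^s)$ as $x\to0$, with $q\ne0$, then $N(q)\ge1$.
\end{lem}

\begin{proof}
Suppose that $N(q)<1$. Let $p=q/N(q)$ and $G=G_p$. Let $\mathcal S$ be the set of functions $w$ such that $0\le w\le G$, \eqref{in} holds in $\R^7$, and $\|w_r\|\ge\delta_0$ for all $r>0$.

The set $\mathcal S$ is invariant under $w\mapsto w_r$. It is compact for $\|\cdot\|$. Indeed, its elements are nonnegative subsolutions, so they are bounded in $H^s_{loc}$ by Caccioppoli's inequality, and \eqref{in} passes to the limit by Fatou's lemma. For the same reasons, and by Lemma \ref{nondeg}, the rescalings $u_r$ subconverge as $r\to0$ to some $w\in\mathcal S$ with $w\le N(q)^sG$.

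Let $m$ be the least number such that $w\le mG$ for some $w\in\mathcal S$. Then $0<m<1$. For such a $w$, the function $mG-w\ge0$ is a supersolution in $\{p\cdot x>0\}$. If it is not zero, Hopf's lemma gives $mG-w\ge cG$ in $B_1$, and a blow-up of $w$ contradicts the choice of $m$. So $w=mG$ satisfies \eqref{in}.

By approximation from above, \eqref{in} implies
$$|\{0<w\le g\}|\le-2\E(w,g)+\E(g,g)$$
for all continuous $g\ge0$ in $H^s$ with compact support. Take $g(x)=w(x)-w(x-\eps\zeta(x)p/|p|)$, with $\eps>0$ small, $0\le\zeta\in C^\infty_c$ and $I:=\int_{\{p\cdot x=0\}}\zeta>0$. The left side is $\eps I+o(\eps)$. Since $G$ is a critical point of $J$, the right side is $m^2\eps I+o(\eps)$. This contradicts $m<1$.
\end{proof}

\subsection{Proof of Theorem \ref{minimal}}
Let $\ol W^\lambda(x)=\lambda^s\ol W(x/\lambda)$. By \eqref{order}, $v=u_s\le\ol W^\lambda$ outside $B_1$ for all $\lambda>0$, and $v\le\ol W^\lambda$ everywhere for large $\lambda$. Let $\lambda_0$ be the infimum of the $\lambda$ for which $v\le\ol W^\lambda$ in $\R^7$.

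Suppose that $\lambda_0>0$. For $\lambda<\lambda_0$ there are points of $B_1$ where $v>\ol W^\lambda$. By Lemma \ref{cont}, as $\lambda\to\lambda_0$ they accumulate at a point
$$x\in\ol B_1\cap\ol{\{v>0\}},\qquad v(x)=\ol W^{\lambda_0}(x),$$
while $v\le\ol W^{\lambda_0}$ in $\R^7$.

If $x\in B_1$, then $v(x)=0$ by Lemma \ref{nocontact}, and \eqref{in} holds near $x$. If $x\in\p B_1$, then $v(x)=u_s(x)$, so $x\notin\ol\C_s$ by \eqref{order}. Thus $u_s$ vanishes near $x$, and $(v-\zeta)_+$ is an admissible competitor for every $\zeta\ge0$ supported near $x$. So again $v(x)=0$, and \eqref{in} holds near $x$.

In both cases, one of the two pieces of $\ol W^{\lambda_0}$ lies above $v$ near $x$ and vanishes at $x$. Then $x$ is on the free boundary of that piece, where its slope is less than $1$. This contradicts Lemma \ref{onesided}. Hence $\lambda_0=0$. By \eqref{wt}, $\ol W^\lambda\to u_s$ pointwise as $\lambda\to0$. Therefore $v\le u_s$.

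Now slide $\ul W^\lambda(x)=\lambda^s\ul W(x/\lambda)$, which vanishes in $B_1$ for large $\lambda$. If the infimum $\lambda_0$ of the $\lambda$ with $\ul W^\lambda\le v$ is positive, we find in the same way a contact point $x\in\ol B_1$ in the closure of $\{\ul W^{\lambda_0}>0\}$. By \eqref{order}, $x\in B_1$. By Lemma \ref{nocontact}, $v(x)=0$.

So $x\in F(v)$, and one of the two pieces of $\ul W^{\lambda_0}$ touches $v$ from below at $x$, with a smooth free boundary and slope greater than $1$. Taking for $\varphi$ a suitable multiple of the signed distance to that free boundary, we contradict Definition \ref{visc}. Hence $v\ge u_s$.

We conclude that $v=u_s$. So $u_s$ is a minimizer in $B_1$ and, by homogeneity, in $\R^7$. This completes the proof of Theorem \ref{mainT}. \qed

\end{document}
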